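\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\begin{document}
\title{The Kazdan--Warner Problem for Concave Curvature Functions
on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $N$ be a smooth compact manifold without boundary, of dimension
$n\geq 3$. This paper concerns the equation
\begin{align}
\label{main}
F[g]=\psi(x)>0,
\end{align}
in which the unknown is a Riemannian metric $g$ on $N$, and $F[g]$ is a
concave function of its curvature tensor. The leading example is
$F[g]=\sigma_k^{1/k}(\pm A_g)$ with $2\leq k\leq n$, where $A_g$ is the
Schouten tensor. Kazdan and Warner \cite{KW} determined which functions
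are scalar curvatures of metrics on $N$. We answer the corresponding
question for (\ref{main}) in the elliptic range.

Under $O(n)$, the algebraic curvature tensors on $\mathbf{R}^n$ split
into a scalar part, a trace-free Ricci part and, if $n\geq4$, a Weyl
part. Let $V$ be the sum of the scalar part and at least one other part,
and let $\pi$ be the orthogonal projection onto $V$. We write $I$ for
the Euclidean metric and $\odot$ for the Kulkarni--Nomizu product, so
that the unit sphere has curvature tensor $\frac12 I\odot I$.

\begin{definition}
\label{def}
Let $\Gamma\subset V$ be an $O(n)$-invariant open convex cone. A
{\em curvature function} on $\Gamma$ is an invariant function
$F\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ which is positive in
$\Gamma$, zero on $\partial\Gamma$, concave, homogeneous of degree one,
and satisfies at each $B\in\Gamma$
\begin{align}
\label{i}
&DF(B)\,\pi\big((\xi\otimes\xi)\odot I\big)>0
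\quad\mbox{for all }\xi\in\mathbf{R}^n\setminus\{0\},\\
\label{ii}
&D^2F(B)(X,X)<0\quad\mbox{whenever } X\neq0 \mbox{ and } DF(B)X=0.
\end{align}
\end{definition}
Condition (\ref{i}) says that conformal deformations are elliptic, and
(\ref{ii}) says that the level sets of $F$ are strictly convex. Fix a
sign $\eps=\pm1$, and put $B_g=\eps\,\pi(Rm_g)$, computed in a
$g$-orthonormal frame. We call $g$ {\em admissible} if $B_g\in\Gamma$
everywhere, and we then write $F[g]=F(B_g)$. This does not depend on the
frame.

\begin{theorem}
\label{maintheorem}
Let $g$ be a smooth admissible metric, let $\psi\in C^\infty(N)$ satisfy
$0<\psi<F[g]$, and let $0<\beta<1$. Then every $C^{1,\beta}$
neighborhood of $g$ contains a smooth admissible metric $\tilde g$ with
$F[\tilde g]=\psi$.
\end{theorem}

Since $F[cg]=c^{-1}F[g]$, the inequality $\psi<F[g]$ can always be
arranged by scaling. Therefore, {\em if $N$ has one admissible metric,
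then every smooth positive function is $F[\tilde g]$ for some smooth
admissible $\tilde g$.} We also determine which metrics can be
approximated by solutions.

\begin{theorem}
\label{closure}
Let $\psi>0$ be smooth. A smooth metric $g$ is a $C^1$ limit of smooth
admissible solutions of {\em(\ref{main})} if and only if $g$ is
admissible and $F[g]\geq\psi$.
\end{theorem}

Both theorems fail for the scalar curvature, which converges as a
distribution when the metrics converge in $C^1$.

The proof starts from an idea of Viaclovsky \cite{V}. He solved
\begin{align}
\label{jeff}
\sigma_k^{1/k}\Big(\nabla^2u+du\otimes du-\frac{|\nabla u|^2}{2}g+S\Big)
=\psi(x,u),\qquad S\in\Gamma_k^+,
\end{align}
with no hypothesis on the curvature of $g$, whenever one constant is a
strict subsolution and a larger constant is a strict supersolution
\cite[Theorem 1]{V}. For the curvature equation in the positive cone the
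right hand side is a multiple of $e^{-2u}$, and the barriers come in the
wrong order. We restore the order by letting $u$ play two roles. It is a
conformal factor, which makes the equation elliptic. It is also the
amplitude of a small rapid oscillation of the background metric, which
lowers $F$ by concavity. The constants $0$ and $1$ then become barriers.
As in the last section of \cite{V}, the resulting equation is nonlocal
and is solved by a fixed point theorem. A preliminary corrugation makes
the required correction small. For this reason we never need a $C^2$
estimate for large solutions, which is the estimate left open in
\cite{V} for the negative cone.

The corrugation is in the style of Nash \cite{Nash} and Gromov
\cite{Gromov}. Placing one model deformation in each ball of a fine
covering is a device of Lohkamp \cite{Lohkamp1}, who also lowered the
scalar curvature to approximately prescribed values by $C^0$-small
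deformations \cite{Lohkamp2}. Fu, Wang and Wu \cite{FWW} observed, for
a different underdetermined concave equation on complex tori, that
every smaller constant is attained.

\subsection{The $\sigma_k$-curvature}
Recall that $A_g=\frac1{n-2}\big(Ric-\frac{R}{2(n-1)}g\big)$, that
$\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$, and that
$\Gamma_k^-=-\Gamma_k^+$. Theorem \ref{maintheorem} contains the
following.

\begin{theorem}
\label{sigmak}
Let $2\leq k\leq n$, and suppose that $N$ has a metric with
$A_g\in\Gamma_k^{\pm}$. Then for every smooth $\psi>0$ there is a smooth
metric $\tilde g$ with
\begin{align*}
A_{\tilde g}\in\Gamma_k^\pm,\qquad \sigma_k(\pm A_{\tilde g})=\psi .
\end{align*}
In particular, $N$ has a metric of constant $\sigma_k$-curvature in the
same cone. The same holds with the Ricci tensor in place of $A$.
\end{theorem}

Earlier existence theorems are mostly conformal. In the positive cone, a
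conformal metric of constant $\sigma_k$-curvature exists for $k=2$
\cite{CGY,GeW,STW}, on locally conformally flat manifolds
\cite{GuanW,LiLi}, for $k>n/2$ \cite{GV2}, and for $k=n/2$ \cite{LN1};
see \cite{GWW} for a recent account. For $3\leq k<n/2$ the equation is
not variational in general. In the negative cone, Gursky and Viaclovsky
\cite{GV1} treated the Ricci tensor and other modifications of $A$. For
$A$ itself one has Lipschitz viscosity solutions \cite{LN2}. On Euclidean
domains these may fail to be differentiable \cite{LN2,DN}, although they
are smooth on convex domains \cite{Wu}. Non-conformal deformations were
studied in \cite{SA,CLY}, for $\sigma_2$ and for conformally variational
invariants, starting from local surjectivity of the curvature map.

To our knowledge, Theorem \ref{sigmak} is new even for constant $\psi$
in two ranges: in the positive cone for $3\leq k<n/2$, and in the
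negative cone for all $k\geq2$. Theorem \ref{maintheorem} also applies
to functions involving the Weyl tensor; see Section \ref{examples}.

Our metrics generally leave the conformal class of $g$. Thus we do not
settle the conformal existence conjecture of \cite{V}. What follows for
that problem is that, in either cone, the smoothly solvable conformal
classes are $C^{1,\beta}$-dense among the admissible ones.

\section{Ellipticity}
For $B\in\Gamma$ we put
\begin{align*}
\ell_B=DF(B),\qquad Q_B(X)=-\tfrac12D^2F(B)(X,X)\geq0,
\end{align*}
and define a symmetric matrix $a_B^{ij}$ by
\begin{align*}
a_B^{ij}S_{ij}=\ell_B\big(\pi(S\odot I)\big)
\quad\mbox{for all symmetric } S.
\end{align*}
By (\ref{i}), $a_B$ is positive definite. For $\hat g=e^{-2v}g$, the
$(0,4)$ curvature tensors are related by
\begin{align}
\label{conformal}
Rm_{\hat g}=e^{-2v}\Big(Rm_g+\big(\nabla^2v+dv\otimes dv
-\tfrac12|\nabla v|^2g\big)\odot g\Big).
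\end{align}
So $F[e^{-2\eps v}g]=\psi$ is an elliptic equation for $v$ at any
admissible solution.

In any coordinate system $y$,
\begin{align}
\label{riem}
Rm_g=-\tfrac12\sum_{i,j}(dy^idy^j)\odot\partial_i\partial_jg
+q_0(g,\partial g),
\end{align}
where $q_0$ is smooth, and quadratic in $\partial g$. Accordingly, for a
symmetric tensor field $h$ on $\mathbf{R}^n$ we define the constant
coefficient operator
\begin{align*}
\Lambda h=-\tfrac12\,\pi\Big(\sum_{i,j}(dx^idx^j)\odot D_iD_jh\Big).
\end{align*}
It commutes with Euclidean motions, and
\begin{align}
\label{lambdaconf}
\Lambda(-2vI)=\pi(D^2v\odot I),\qquad
\ell_B\big(\Lambda(-2vI)\big)=a_B^{ij}D_iD_jv .
\end{align}

Given orthonormal covectors $e^1,e^2,e^3$ and $B\in\Gamma$, let
\begin{align*}
U_\vartheta&=\cos\vartheta\,(e^2\otimes e^2-e^3\otimes e^3)
+\sin\vartheta\,(e^2\otimes e^3+e^3\otimes e^2),\\
H_\vartheta&=U_\vartheta-
\frac{\ell_B\big(\pi((e^1\otimes e^1)\odot U_\vartheta)\big)}
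{a_B(e^1,e^1)}\,I,\qquad
Z_\vartheta=\pi\big((e^1\otimes e^1)\odot H_\vartheta\big).
\end{align*}

\begin{lemma}
\label{waves}
We have $\int_0^{2\pi}H_\vartheta\,d\vartheta=0$,
$\ell_B(Z_\vartheta)=0$, and $Z_\vartheta\neq0$.
\end{lemma}
\begin{proof}
The first two statements are clear. For the third, after rotating
$e^2,e^3$ we may take $\vartheta=0$. The tensor
$T=(e^1\otimes e^1)\odot U_0$ has sectional curvatures $K_{12}=1$ and
$K_{13}=-1$, and zero on the other coordinate planes. Its Ricci tensor
is $U_0$, which is trace-free and nonzero. If $n\geq4$ then
$K_{12}+K_{34}\neq K_{13}+K_{24}$, so $T$ is not of the form $S\odot I$
and its Weyl part is nonzero too. Hence $\pi T\neq0$. Exchanging $e^2$
and $e^3$ changes the sign of $T$ and fixes $(e^1\otimes e^1)\odot I$.
So $\pi T$ is not a multiple of $\pi((e^1\otimes e^1)\odot I)$.
\end{proof}

\begin{lemma}
\label{rays}
Let $B\in\Gamma$, $Z\neq0$ and $\ell_B(Z)=0$. Then $t\mapsto F(B+tZ)$
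has negative derivative for $t>0$ as long as $B+tZ\in\Gamma$, and it
reaches zero at a finite $t$. If $\cC\subset\Gamma$ is compact and
$c>0$, then
\begin{align*}
\cC^*=\{B+Z\in\Gamma:\ B\in\cC,\ \ell_B(Z)=0,\ F(B+Z)\geq c\}
\end{align*}
is a compact subset of $\Gamma$.
\end{lemma}
\begin{proof}
The function is concave. At $t=0$ its first derivative vanishes, and its
second derivative is negative by (\ref{ii}). This gives the first
statement. By compactness there are $t_0,c_0>0$ such that
$B+t_0Z\in\Gamma$ and $F(B+t_0Z)\leq F(B)-c_0$ for all $B\in\cC$ and all
unit $Z\in\ker\ell_B$. Concavity then gives
$F(B+tZ)\leq F(B)-c_0t/t_0$ for $t\geq t_0$, so $\cC^*$ is bounded. It
is closed because $F$ vanishes on $\partial\Gamma$.
\end{proof}

\section{Approximate solutions}
The point of the next proposition is that the set $\cC$ does not depend
on the accuracy $\eta$.

\begin{proposition}
\label{approx}
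Let $g,\psi,\beta$ be as in Theorem \ref{maintheorem}. There is a
compact invariant set $\cC\subset\Gamma$ with the following property.
For every $\eta>0$ with $\psi+3\eta<F[g]$, each $C^{1,\beta}$
neighborhood of $g$ contains a smooth metric $g'$ such that
\begin{align*}
B_{g'}\in\cC,\qquad \eta\leq F[g']-\psi\leq4\eta .
\end{align*}
\end{proposition}
\begin{proof}
Choose coordinate balls $O_1,\dots,O_J$ and functions
$\chi_j\in C_c^\infty(O_j)$ with $0\leq\chi_j\leq1$, such that the sets
$\{\chi_j=1\}$ cover $N$. Let $\cC_0\subset\Gamma$ be a compact
invariant set containing all values of $B_g$. Using Lemma \ref{rays}
with $c=\min\psi$, let $\cC_j\subset\Gamma$ be a compact invariant
neighborhood of $\cC_{j-1}^*$. We take $\cC=\cC_J$.

Put $\tau_j=\psi+(3-j/J)\eta$ and $g_0=g$. Suppose that we have a smooth
metric $g_{j-1}$ with $B:=B_{g_{j-1}}\in\cC_{j-1}$ and $F(B)>\tau_j$.
This holds for $j=1$. On $O_j$ take a smooth $g_{j-1}$-orthonormal
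coframe with $e^1=dz/|dz|$, where $z$ is the first coordinate, and form
$H_\vartheta$ and $Z_\vartheta$ at each point. By Lemmas \ref{waves} and
\ref{rays} there is a unique $r(x,\vartheta)>0$ with
\begin{align*}
F(B+rZ_\vartheta)=\tau_j .
\end{align*}
It is smooth by the implicit function theorem. Introduce a new angle
\begin{align*}
\theta=\gamma(x)\int_0^\vartheta\frac{d\vartheta'}{r(x,\vartheta')},
\end{align*}
where $\gamma(x)>0$ is chosen so that $\theta=2\pi$ when
$\vartheta=2\pi$. Then
\begin{align*}
\int_0^{2\pi}rH_\vartheta\,d\theta
=\gamma\int_0^{2\pi}H_\vartheta\,d\vartheta=0 .
\end{align*}
Hence there is a unique symmetric tensor $P(x,\theta)$, periodic and of
mean zero in $\theta$, with
\begin{align*}
\partial_\theta^2P=-2\chi_j|dz|^{-2}\,rH_\vartheta .
\end{align*}
It is smooth, and it vanishes outside the support of $\chi_j$. For large
$\lambda$ define
\begin{align*}
g_j=g_{j-1}+\eps\lambda^{-2}P(x,\lambda z(x)).
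\end{align*}
The difference $g_j-g_{j-1}$ is $O(\lambda^{-1})$ in $C^1$ and $O(1)$ in
$C^2$, so it tends to zero in $C^{1,\beta}$. By (\ref{riem}), in nearby
orthonormal frames,
\begin{align*}
B_{g_j}=B+\chi_jrZ_\vartheta+O(\lambda^{-1}),
\end{align*}
where $\vartheta$ corresponds to $\theta=\lambda z(x)$. Lemma \ref{rays}
gives
\begin{align*}
\tau_j\leq F(B+\chi_jrZ_\vartheta)\leq F(B),
\end{align*}
with equality on the left where $\chi_j=1$. In particular
$B+\chi_jrZ_\vartheta\in\cC_{j-1}^*$. So for large $\lambda$ we have
$B_{g_j}\in\cC_j$ and
\begin{align*}
\tau_{j+1}<F[g_j]&\leq F[g_{j-1}]+\eta/J\quad\mbox{on } N,\\
F[g_j]&\leq\tau_j+\eta/J\quad\mbox{on }\{\chi_j=1\}.
\end{align*}
This completes the inductive step. Finally, $g'=g_J$ satisfies
$F[g']>\tau_{J+1}\geq\psi+\eta$, and on $\{\chi_j=1\}$ it satisfies
$F[g']\leq\tau_j+\eta\leq\psi+4\eta$.
\end{proof}

\section{The conformal equation}
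\label{equation}
The next four sections prove the following.

\begin{proposition}
\label{exact}
For each compact invariant set $\cC\subset\Gamma$ there is $\eta_0>0$
with the following property. Suppose that $0<\eta\leq\eta_0$, and that
$g$ and $\psi$ are smooth with
\begin{align*}
B_g\in\cC,\qquad \eta\leq F[g]-\psi\leq4\eta .
\end{align*}
Then, for $0<\beta<1$, every $C^{1,\beta}$ neighborhood of $g$ contains
a smooth admissible solution of {\em(\ref{main})}.
\end{proposition}

The metric supplied by Proposition \ref{approx} oscillates rapidly, so
it is essential that $\eta_0$ does not depend on $g$. Below, $C$ denotes
constants depending only on $n$, $F$ and $\cC$. We use two small
parameters, $\delta$ and $\rho$. The smallness required of $\delta$
depends only on $n,F,\cC$. The scale $\rho$ is chosen last, and the
constants in terms written $O(\rho)$ may depend on $g$, $\psi$ and
$\delta$.

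\subsection{Two models}
\begin{lemma}
\label{block}
For each $B\in\cC$ there is a smooth symmetric tensor $\zeta_B$ with
compact support in $\{|x|<1\}\subset\mathbf{R}^n$, such that
$\|\zeta_B\|_{C^3}\leq C$ and
\begin{align*}
\ell_B(\Lambda\zeta_B)\equiv0,\qquad
Q_B(\Lambda\zeta_B)\geq1\quad\mbox{for }|x|\leq\tfrac12 .
\end{align*}
\end{lemma}
\begin{proof}
Take $e^i=dx^i$, and write $L_B=a_B^{ij}D_iD_j$. Fix a smooth function
$\omega$ with compact support in $\{|x|<1\}$, equal to $x_1^4$ for
$|x|\leq\frac12$. Put
\begin{align*}
w=\ell_B\big(\Lambda(\omega U_0)\big),\qquad
\zeta=(L_B\omega)U_0+2wI .
\end{align*}
Since $L_B$ commutes with $\Lambda$, (\ref{lambdaconf}) gives
\begin{align*}
\Lambda\zeta=L_B\Lambda(\omega U_0)-\pi(D^2w\odot I),\qquad
\ell_B(\Lambda\zeta)=L_Bw-L_Bw=0 .
\end{align*}
For $|x|\leq\frac12$ we have
$\Lambda(\omega U_0)=-6x_1^2\,\pi((e^1\otimes e^1)\odot U_0)$, and hence
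$\Lambda\zeta=-12a_B^{11}Z_0$. By Lemma \ref{waves}, (\ref{ii}) and
compactness, $Q_B(\Lambda\zeta)\geq C^{-1}$ there. We take $\zeta_B$ to
be a fixed multiple of $\ze$.
\end{proof}

The second model is the usual Hopf barrier.
\begin{lemma}
\label{hopf}
There is a smooth radial function $\phi$ supported in $\{|x|\leq4\}$
such that, for all $B\in\cC$, $L_B\phi\geq0$ for $|x|\geq\frac12$ and
$L_B\phi\geq1$ for $\frac12\leq|x|\leq3$.
\end{lemma}
\begin{proof}
Let $s=16-|x|^2$, and let $\phi=e^{-\mu/s}$ where $s>0$ and $\phi=0$
elsewhere. Where $s>0$,
\begin{align*}
L_B\phi=\mu s^{-4}\phi\,
\big(4(\mu-2s)\,a_B(x,x)-2s^2\operatorname{tr}a_B\big).
\end{align*}
For $\mu$ large this is positive on $\frac12\leq|x|<4$, for all
$B\in\cC$. Now multiply $\phi$ by a large constant.
\end{proof}

\subsection{The deformation}
A {\em scaled chart} at $p\in N$ is a map $x\mapsto\exp_p(\rho x)$
determined by an orthonormal frame at $p$. Components of tensors are
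taken in the normal coordinates $y=\rho x$, and are viewed as functions
of $x$. The symbol $D$ denotes differentiation in $x$. On any fixed ball
in $x$, and in every $C^m$ norm,
\begin{align}
\label{frozen}
g_{ij}=\delta_{ij}+O(\rho),\qquad B_g=B_g(p)+O(\rho).
\end{align}
Likewise, two scaled charts whose centers lie within a fixed multiple of
$\rho$ differ by a Euclidean motion up to $O(\rho)$. We fix
$\alpha=1/4$, and write $\|\cdot\|_\alpha$ for the supremum, over all
scaled charts, of the $C^\alpha$ norm on $\{|x|<1\}$.

Suppose that the components of a symmetric tensor $h$ are bounded in
$C^{2,\alpha}(\{|x|<1\})$, independently of $\rho$. The first
$y$-derivatives of $\rho^2h$ are $O(\rho)$, and its second
$y$-derivatives are $D^2h$. So (\ref{riem}) gives
\begin{align}
\label{expansion}
B_{g+\eps\rho^2h}=B_g(p)+\Lambda h+O(\rho)
\quad\mbox{in } C^\alpha(\{|x|<1\}),
\end{align}
where the frame is obtained from the coordinate frame by
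Gram--Schmidt.

Let $\{p_\nu\}$ be a maximal subset of $N$ with mutual distances at
least $3\rho$. Fix a scaled chart at each $p_\nu$, and let
$B_\nu=B_g(p_\nu)$. The balls $\{|x|<3\}$ in these charts cover $N$, and
the balls $\{|x|<1\}$ are disjoint. For small $\rho$, any ball of radius
$\rho$ meets at most $C$ of the balls $\{|x|\leq4\}$. Define functions
on $N$ by
\begin{align*}
b=\sum_\nu L_{B_\nu}\phi,\qquad
m=\sum_\nu Q_{B_\nu}(\Lambda\zeta_{B_\nu}),
\end{align*}
where the $\nu$th term is computed in the $\nu$th chart and extended by
zero. There is a constant $C_1\geq1$, depending only on $n,F,\cC$, with
$|b|\leq C_1$ and $0\leq m\leq C_1$. We have $m\geq1$ on the union of
the balls $\{|x|\leq\frac12\}$, and $b\geq1$ outside this union. Put
\begin{align*}
\kappa=\frac1{2C_1},\qquad q(t)=\kappa tb+t^2m,\qquad M=2C_1+1 .
\end{align*}
Then at every point of $N$,
\begin{align}
\label{q}
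q(0)=0,\qquad q(1)\geq\kappa,\qquad
q'(t)\leq M\quad\mbox{for }0\leq t\leq1 .
\end{align}
We define $\delta$ by $\eta=\kappa\delta^2/8$, so that small $\eta$
means small $\delta$. The function $f=F[g]-\psi$ satisfies
\begin{align}
\label{f}
\kappa\delta^2/8\leq f\leq\kappa\delta^2/2 .
\end{align}

Let $h_\nu=\delta\zeta_{B_\nu}+2\kappa\delta^2\phi I$ in the $\nu$th
chart, extended by zero. For a function $u$ on $N$ we set
\begin{align}
\label{gu}
g_u=e^{-2\eps\rho^2u}\Big(g+\eps\rho^2\sum_\nu u(p_\nu)\,h_\nu\Big).
\end{align}
We will solve $F[g_u]=\psi$ in the set
\begin{align*}
\cK=\big\{u\in C^{2,\alpha}(N):\ 0\leq u\leq1,\ \
\rho|\nabla u|\leq\delta^{1/2},\ \
\|D^2u\|_\alpha\leq\delta^{3/2}\big\}.
\end{align*}
Let $L=\rho^2a_{B_g}^{ij}\nabla_i\nabla_j$. This is a linear elliptic
operator on $N$ with no zeroth order term.

\begin{proposition}
\label{expand}
For small $\delta$ and $\rho$, and for all $u\in\cK$, the metric $g_u$
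is admissible and
\begin{align}
\label{e0}
\big|F[g_u]-F[g]-Lu+\delta^2q(u)\big|&\leq C\delta^{5/2}+O(\rho),\\
\label{e1}
\big\|F[g_u]-F[g]-Lu\big\|_\alpha&\leq C\delta^2+O(\rho).
\end{align}
\end{proposition}
\begin{proof}
Work on $\{|x|<1\}$ in a scaled chart at $p$, and write $B=B_g(p)$. We
have $g_u=g+\eps\rho^2h$, where
$h=-2uI+\sum u(p_\nu)h_\nu+O(\rho)$ in $C^{2,\alpha}$. Let $Y_\nu$ and
$S_\nu$ denote $\Lambda\zeta_{B_\nu}$ and $D^2\phi$, computed in the
$\nu$th chart and carried to our chart by the corresponding Euclidean
motion. By (\ref{expansion}) and (\ref{lambdaconf}),
$B_{g_u}=B+X+O(\rho)$, where
\begin{align*}
X=\pi(D^2u\odot I)+\sum_\nu u(p_\nu)
\big(\delta Y_\nu-\kappa\delta^2\pi(S_\nu\odot I)\big).
\end{align*}
The $C^\alpha$ norm of $X$ is at most $C\delta$. So $B_{g_u}$ stays in a
fixed compact neighborhood of $\cC$ in $\Gamma$, and $g_u$ is
admissible.

For the indices $\nu$ which contribute, the same motion carries $B_\nu$
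to $B+O(\rho)$, by (\ref{frozen}). Lemma \ref{block} therefore gives
$\ell_B(Y_\nu)=O(\rho)$, and so
\begin{align}
\label{linear}
\ell_B(X)=Lu-\kappa\delta^2\sum_\nu u(p_\nu)L_{B_\nu}\phi+O(\rho)
\quad\mbox{in } C^\alpha .
\end{align}
The remainder $F(B+X)-F(B)-\ell_B(X)$ vanishes to second order at $X=0$,
so its $C^\alpha$ norm is at most $C\delta^2$. Since
$F[g]=F(B)+O(\rho)$, this proves (\ref{e1}).

Pointwise, the remainder is $-Q_B(X)$ up to an error $C\delta^3$. The
$Y_\nu$ have disjoint supports, and
$|X-\delta\sum u(p_\nu)Y_\nu|\leq C\delta^{3/2}$. Hence
\begin{align}
\label{quadratic}
\Big|Q_B(X)-\delta^2\sum_\nu u(p_\nu)^2
Q_{B_\nu}(\Lambda\zeta_{B_\nu})\Big|\leq C\delta^{5/2}+O(\rho).
\end{align}
On the support of $h_\nu$ we have $|u-u(p_\nu)|\leq4\delta^{1/2}$.
Replacing $u(p_\nu)$ by $u$ in (\ref{linear}) and (\ref{quadratic})
therefore costs at most $C\delta^{5/2}$, and gives (\ref{e0}).
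\end{proof}

\section{$C^0$ estimate}
By (\ref{e0}), to leading order our equation is $Lu=\delta^2q(u)-f$.
From (\ref{q}) and (\ref{f}),
\begin{align*}
\delta^2q(0)<f<\delta^2q(1).
\end{align*}
This is the counterpart of the barrier condition \cite[(1.3)]{V} for
equation (\ref{jeff}). To use it, for $u\in\cK$ we define
\begin{align*}
\Phi(u)=F[g_u]-\psi-Lu+M\delta^2u ,
\end{align*}
and let $v=Tu\in C^{2,\alpha}(N)$ be the unique solution of
\begin{align}
\label{T}
M\delta^2v-Lv=\Phi(u).
\end{align}
If $Tu=u$, then $F[g_u]=\psi$.

\begin{proposition}
\label{C0}
For small $\delta$ and $\rho$, we have $0\leq Tu\leq1$ for all
$u\in\cK$.
\end{proposition}
\begin{proof}
Choose $\delta$, and then $\rho$, so that the right hand side of
(\ref{e0}) is at most $\kappa\delta^2/8$. Then
\begin{align*}
\big|\Phi(u)-f-\delta^2(Mu-q(u))\big|\leq\kappa\delta^2/8 .
\end{align*}
By (\ref{q}), $Mt-q(t)$ is nondecreasing on $[0,1]$, so
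$0\leq Mu-q(u)\leq M-\kappa$. With (\ref{f}), this gives
\begin{align*}
0\leq\Phi(u)\leq M\delta^2 .
\end{align*}
Evaluating (\ref{T}) at a minimum and at a maximum of $v$, we obtain
$0\leq v\leq1$.
\end{proof}

\section{$C^{2,\alpha}$ estimate}
\begin{proposition}
\label{C2}
For small $\delta$ and $\rho$, we have $T(\cK)\subset\cK$.
\end{proposition}
\begin{proof}
Let $u\in\cK$ and $v=Tu$. We have $\|u\|_\alpha\leq C$ and
$\|f\|_\alpha\leq C\delta^2+O(\rho)$. So (\ref{e1}) gives
$\|\Phi(u)\|_\alpha\leq C\delta^2$ once $\rho$ is small.

Fix a scaled chart at $p$, and consider the large ball
$\{|x|<1/\delta\}$. The $C^\alpha$ norm of $\Phi(u)$ on this ball is
also at most $C\delta^2$, when $\rho$ is small in terms of $\delta$.
Indeed, for two points less than $\frac12$ apart we use a scaled chart
centered at one of them, and for other pairs we use the bound on
$|\Phi(u)|$.

Now put $x'=\delta x$. On $\{|x'|<1\}$, equation (\ref{T}) reads
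\begin{align*}
\delta^{-2}Lv-Mv=-\delta^{-2}\Phi(u).
\end{align*}
In the variable $x'$, the right hand side has $C^\alpha$ norm at most
$C\delta^{-\alpha}$. The coefficients of $\delta^{-2}L$ differ by
$O(\rho)$ in $C^\alpha$ from those of the constant coefficient operator
$a_{B_g(p)}^{ij}\partial_{x'_i}\partial_{x'_j}$, whose ellipticity
constants depend only on $n,F,\cC$. By Proposition \ref{C0} and the
interior Schauder estimate \cite[Corollary 6.3]{GT},
\begin{align*}
\|v\|_{C^{2,\alpha}(\{|x'|<1/2\})}\leq C\delta^{-\alpha}.
\end{align*}
Returning to the variable $x$, and recalling that $\alpha=1/4$, we find
\begin{align*}
\rho|\nabla v|\leq C\delta^{3/4},\qquad
\|D^2v\|_\alpha\leq C\delta^{7/4}.
\end{align*}
For small $\delta$ these are at most $\delta^{1/2}$ and $\delta^{3/2}$,
respectively.
\end{proof}

\section{Existence}
We now prove Proposition \ref{exact}. Choose $\eta_0$ so that $\delta$
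is as small as required above. This choice depends only on $n,F,\cC$.
Then take any sufficiently small $\rho$.

The set $\cK$ is nonempty, convex, and compact in $C^2(N)$. If
$u_j\to u$ in $C^2$ within $\cK$, then $\Phi(u_j)\to\Phi(u)$ uniformly.
By the maximum principle $Tu_j\to Tu$ uniformly, and the convergence is
in $C^2$ because $Tu_j\in\cK$. Thus $T:\cK\to\cK$ is continuous, and
Schauder's theorem \cite[Theorem 11.1]{GT} gives a fixed point $u$. The
metric $g_u$ is admissible and satisfies $F[g_u]=\psi$.

Once $u$ is fixed, the metric in parentheses in (\ref{gu}) is smooth.
By (\ref{conformal}) and (\ref{i}), $u$ is a $C^{2,\alpha}$ solution of
an elliptic equation with smooth data, and so it is smooth
\cite[Lemma 17.16]{GT}. In a fixed atlas, $g_u-g$ is $O(\rho)$ in $C^1$
and $O(1)$ in $C^2$. Hence $g_u\to g$ in $C^{1,\beta}$ as $\rho\to0$.
This proves Proposition \ref{exact}.

\begin{proof}[Proof of Theorem \ref{maintheorem}]
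Take $\cC$ from Proposition \ref{approx}, and then $\eta_0$ from
Proposition \ref{exact}. Choose $\eta\leq\eta_0$ with
$\psi+3\eta<F[g]$. Proposition \ref{approx} gives a metric $g'$ as close
to $g$ as we wish, and Proposition \ref{exact} gives a solution as close
to $g'$ as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
If $g$ is admissible and $F[g]\geq\psi$, then $F[(1-t)g]>\psi$ for
$0<t<1$. We apply Theorem \ref{maintheorem} and let $t\to0$.

Conversely, let admissible solutions $g_j$ converge to $g$ in $C^1$. On
a coordinate ball, the Gram--Schmidt frames of $g_j$ converge in $C^1$
to that of $g$. By (\ref{riem}), $B_{g_j}$ is the sum of a uniformly
convergent term and a term linear in $\partial^2g_j$ whose coefficients
converge in $C^1$. Integrating by parts, we see that $B_{g_j}\to B_g$ as
distributions. For each fixed $B\in\Gamma$, concavity and homogeneity
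give $\ell_B(B_{g_j})\geq F(B_{g_j})=\psi$. Therefore
$\ell_B(B_g)\geq\psi$ everywhere. For $c>0$, the set
$\{X\in\Gamma:F(X)\geq c\}$ is closed and convex, and its supporting
half-spaces are of the form $\{\ell_B\geq c\}$. So $B_g(x)$ lies in this
set with $c=\psi(x)$.
\end{proof}

\section{Examples}
\label{examples}
\subsection{Proof of Theorem \ref{sigmak}}
Let $\mathcal{S}$ be an injective equivariant linear map from $V$ to the
symmetric endomorphisms of a Euclidean representation $E$ of $O(n)$.
Assume that $\mathcal{S}\pi((\xi\otimes\xi)\odot I)$ is nonnegative and
nonzero for $\xi\neq0$, and that $\mathcal{S}(I\odot I)$ is positive
definite.

\begin{lemma}
\label{garding}
For $2\leq k\leq\dim E$, $F=\sigma_k^{1/k}\circ\mathcal{S}$ is a
curvature function on $\Gamma=\mathcal{S}^{-1}(\Gamma_k^+)$.
\end{lemma}
\begin{proof}
On $\Gamma_k^+$ the function $\sigma_k^{1/k}$ is concave and has
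positive definite derivative, and it vanishes on the boundary
\cite{Garding,CNS}. So only (\ref{ii}) needs proof. Since $\sigma_k$ is
hyperbolic with respect to each point of $\Gamma_k^+$ \cite{Garding},
\begin{align*}
\sigma_k(\mathcal{S}B+t\mathcal{S}X)
=\sigma_k(\mathcal{S}B)\prod_{i=1}^k(1+t\mu_i)
\end{align*}
with real $\mu_i$. If $DF(B)X=0$, then $\sum\mu_i=0$ and
$D^2F(B)(X,X)=-\frac1kF(B)\sum\mu_i^2$. Suppose that this vanishes. Then
the whole line $\mathcal{S}B+t\mathcal{S}X$ lies in
$\Gamma_k^+\subset\Gamma_2^+$, so both $\mathcal{S}X$ and
$-\mathcal{S}X$ lie in $\overline{\Gamma_2^+}$. This gives
$\sigma_1(\mathcal{S}X)=0$ and
$|\mathcal{S}X|^2=-2\sigma_2(\mathcal{S}X)\leq0$. Hence $X=0$.
\end{proof}

Take $V$ to be the sum of the scalar and trace-free Ricci parts. The
Schouten tensor of $(\xi\otimes\xi)\odot I$ is $\xi\otimes\xi$, and its
Ricci tensor is $(n-2)\xi\otimes\xi+|\xi|^2I$. So Lemma \ref{garding}
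applies when $\mathcal{S}$ is either the Schouten or the Ricci tensor.
Theorem \ref{sigmak} follows from Theorem \ref{maintheorem}, applied
after scaling $g$ and with $\psi^{1/k}$ in place of $\psi$.

\subsection{Further examples}
$\bullet$ If $N$ is connected and $\sigma_2(A_g)>0$, then $A_g$ lies
everywhere in $\Gamma_2^+$ or everywhere in $\Gamma_2^-$. So either
every smooth positive function on $N$ is a $\sigma_2$-curvature, or none
is.

\medskip\noindent
$\bullet$ Let $V$ be the space of all curvature tensors, and let
$\mathcal{S}$ be the curvature operator on $E=\Lambda^2\mathbf{R}^n$.
The operator of $(\xi\otimes\xi)\odot I$ is $|\xi|^2$ times the
projection onto $\xi\wedge\mathbf{R}^n$, so Lemma \ref{garding} applies.
For instance, a manifold with negative curvature operator has a metric
whose curvature operator is negative and has constant determinant.

\medskip\noindent
$\bullet$ Let $V$ again be the whole space, and let $\Gamma$ be the cone
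of tensors $B$ with positive sectional curvature $K_B$. For $p\geq n-2$
put
\begin{align*}
F(B)=\Big(\int K_B^{-p}\Big)^{-1/p},
\end{align*}
where we integrate over the Grassmannian of $2$-planes with its
invariant probability measure. If $B\in\partial\Gamma$, then $K_B$
vanishes at least quadratically at some plane. The Grassmannian has
dimension $2(n-2)$, so the integral diverges, and $F$ tends to zero at
$B$ by Fatou's lemma. Condition (\ref{i}) holds because
$(\xi\otimes\xi)\odot I$ has nonnegative sectional curvature, not
identically zero. Also, $D^2F(B)(X,X)$ is a negative multiple of the
variance of $K_X/K_B$ for the weight $K_B^{-p}$, while $DF(B)X$ is a
positive multiple of its mean. This gives concavity and (\ref{ii}).
Therefore every compact manifold of positive, or of negative, sectional
curvature has a metric with curvature of the same sign for which the
average of $|K|^{-p}$ over the planes at a point is constant on $N$.

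\end{document}
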